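\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{slashed}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}

\newcommand{\pr}{\noindent{\bf Proof}. }
\newcommand{\rem}{\noindent{\bf Remark}. }
\newcommand{\rems}{\noindent{\bf Remarks}. }
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\hs}{\hspace{1cm}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\bg}{\bar g}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cU}{{\cal U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\bbR}{\mathbb{R}}
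\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\re}{\textrm{Re}\,}
\newcommand{\im}{\textrm{Im}\,}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\begin{document}

\title{Mass generation in the Gross-Neveu model, uniformly in the ultraviolet cutoff and for any number of flavors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the massless Gross-Neveu model in two dimensions with $n \geq 2$ flavors, in a lattice regularization and in arbitrarily large volume. A running coupling constant is defined by the response of the vacuum energy to a background field. We prescribe an arbitrarily small value for it at unit length and let the lattice spacing go to zero. We show that states carrying flavor have a mass gap and that the discrete chiral symmetry is broken, with bounds uniform in the lattice spacing. There is no assumption that $n$ is large. The region of strong coupling is crossed by a variational argument in the $SU(2)$ current algebra.
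\end{abstract}

\section{Introduction}

In an asymptotically free quantum field theory the effective coupling is small at short distances and grows with the length scale. The standard example with fermions is the massless Gross-Neveu model in two dimensions, which has $n\geq 2$ flavors and the action
\be
S(\psi) = \int \Big( \bar\psi \slashed{\partial} \psi - \frac g2 (\bar\psi \psi)^2 \Big) dx
\ee
Dimock and Yuan \cite{DY} prescribe a small value for the coupling at unit length. They follow the renormalization group flow from the cutoff to this scale, and obtain bounds in unit volume which are uniform in the cutoff. Any such flow has to stop where the coupling is no longer small. The predictions of Gross and Neveu \cite{GN} concern what happens beyond that point. The chiral symmetry $\bar\psi\psi \to -\bar\psi\psi$ should break, and the fermions should acquire a mass which stays positive in physical units as the cutoff is removed.

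In this paper we prove both statements for every $n \geq 2$. We use a reflection positive lattice regularization. The running coupling $\bg(R)$ is the relative amount by which the response to a flavor chemical potential varying on the scale $R$ falls short of its value for free massless fermions. We fix any small $\de>0$ and take as the physical unit of length the scale $\xi$ beyond which $\bg(R) \geq \de$. We show that $\xi$ is finite and diverges in lattice units as $g \to 0$. The mass is at least a constant times $\xi^{-1}$, and chiral order sets in at a constant times $\xi$. The constants do not depend on the cutoff.

The mechanism is the following. The flavor symmetry contains $SU(2)$. A slow twist of the $SU(2)$ frame costs an energy governed by a stiffness, and a slowly varying field gains an energy governed by a susceptibility. For free fermions both coefficients are $1/4\pi$ in our normalization. We show that if their product is less than $(1/4\pi)^2$, then the stiffness can be lowered further by an explicit operator which is cubic in the charge densities. Hence its infimum is zero. This is a variational form of the fact that the level of a unitary $SU(2)$ current algebra cannot lie between zero and one \cite{Wit}. The argument is carried out in the continuum, and that is the source of the uniformity. Once the stiffness is small, a height function is pinned and a Peierls argument applies.

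Here is the earlier work. The ultraviolet problem with a bare mass or in finite volume was solved by Gawedzki and Kupiainen \cite{GK} and by Feldman, Magnen, Rivasseau, and S\'en\'eor \cite{FMRS}. See also \cite{DR}, \cite{DY}, \cite{Dim}, \cite{Duch}. For the infrared problem, Kopper, Magnen, and Rivasseau \cite{KMR} proved mass generation for large $n$ with a fixed cutoff. Fabbri and Goller \cite{FG} proved chiral long range order for large $n$ at fixed lattice spacing, and they single out uniformity in the cutoff as the main open problem. For the bosonic $O(3)$ and $O(4)$ models, a massive continuum limit and sharp mass bounds have recently been announced \cite{OAI}. We do not use those results.

Several of our ingredients are borrowed. The lattice is of light-cone type \cite{DdV}. Background fields were used to define running couplings in \cite{LNWW}, and to compute the Gross-Neveu mass from the Bethe ansatz in \cite{FNW}. We use complex gauge transformations as in \cite{MS}, the stiffness of Kohn \cite{Kohn}, and minimization over local correctors as in \cite{Var}. The trial state in section \ref{flow} is suggested by the Sugawara formula and the Knizhnik-Zamolodchikov equation \cite{KZ}. The periodic corrector in section \ref{return} is of the kind used in \cite{LJ}. The order parameter is the twist operator of \cite{LSM}, \cite{AGL}.

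Our results are uniform bounds. We do not construct the limiting Schwinger functions, we do not prove a gap for flavor neutral excitations, and we do not obtain the expected formula $\log \xi \sim \textrm{const}/g$.

\section{Preliminaries}

\subsection{Notation}

Let $c_{x,i}$ be fermion annihilation operators, with $x \in \bbZ$ and $i=1,\dots,n$. Put $t^i_x = c^\dag_{x,i}c_{x+1,i} + c^\dag_{x+1,i}c_{x,i}$. For $0<\theta<\pi/2$ define a positive operator on the bond $\{x,x+1\}$ by
\be
\Gamma_x(\theta) = \prod_{i=1}^n \cos\theta \ e^{s t^i_x} \hs \sinh s = \tan \theta
\ee
Let $\nu$ be an even probability measure supported in a small interval $[-\de_0,\de_0]$, with variance $g>0$. The gate is $\Gamma_x = \int \Gamma_x(\pi/4+\si) d\nu(\si)$. The transfer matrix $T$ and the Hamiltonian $H\geq 0$ are defined by
\be
A = \prod_{x \textrm{ even}} \Gamma_x \qquad B = \prod_{x \textrm{ odd}} \Gamma_x \qquad M = B^{\frac12}A^{\frac12} \qquad T = MM^\dag = \|T\| e^{-H}
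\ee
A pair $\{2y,2y+1\}$ is a \emph{cell}. Lengths are measured in cells, and $T$ advances the time by one. At $g=0$ the model consists of $n$ free massless Dirac fermions with velocity one (appendix \ref{A}). Expanding in $\si$ gives
\be \label{V}
\Gamma_x = \Gamma_x(\pi/4)\Big(1 + gV_x + \cO(\de_0^2 g)\Big) \hs V_x = \tfrac12(m_x^2+m_x-n)
\ee
where $m_x = \sum_i(\sqrt2\, t^i_x-1)$. The lattice version of $\bar\psi\psi$ is $(-1)^xm_x$. So this is the Gross-Neveu interaction, and $(-1)^x\si$ is its auxiliary field.

The gates commute with $SU(n)$. We use the subgroup $SU(2)$ acting on the flavors $1,2$, with generators $S^\al_x = \frac12 c_x^\dag\tau^\al c_x$. For any operator $O$ we write
\be
O_+ = MOM^{-1} \hs O_- = (M^\dag)^{-1}OM^\dag
\ee
These are local if $O$ is, and $(O^\dag)_+ = (O_-)^\dag$. The real and imaginary parts of an operator are its Hermitian parts. The letter $C$ denotes a constant which may change from line to line.

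\subsection{Symmetries}

In the occupation number basis $\Gamma_x(\theta)$ is a product of one factor for each flavor. The factor is $\cos\theta$ if the two sites are both empty or both occupied, $\sin\theta$ if a single particle hops, and $1$ if it stays. Draw an upward arrow for an occupied site and a downward arrow for an empty one. Then we have $n$ six-vertex models on a square lattice turned by $\pi/4$, which share the variable $\theta$ at each vertex.

On a ring of $L$ cells we take the boundary condition for which all weights are nonnegative. Then $\textrm{Tr}\, T^\tau$ defines a probability measure on arrow configurations on an $L\times\tau$ torus. Its limit as $\tau\to\infty$ is denoted $\lan\cdot\ran_L$. The ring and the open chain differ by one gate, which is bounded and has a bounded inverse. Hence $\log\|T\| = pL+\cO(1)$ for both, with the same $p$. Operator identities involving $SU(2)$ always refer to the open chain.

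The weights have the following symmetries.
\begin{enumerate}
\item Permutation of the flavors, and reversal of all arrows of one flavor.
\item Reflections, and rotations by $\pi/2$. A rotation exchanges $\cos \theta$ and $\sin\theta$, and $\nu$ is even.
\item The diagonal shift which exchanges $A$-vertices and $B$-vertices. It changes the sign of $(-1)^xm_x$ and is the chiral symmetry.
\end{enumerate}

Each flavor has a height function $h^i$ on the faces. It changes by $\pm\frac12$ across an edge according to the arrow. We normalize it modulo one by requiring $h^i\in\bbZ$ on the faces which lie between two neighboring $B$-vertices of a row. Given $\ell$, let
\be
\sV(z) = \exp\Big( 2\pi i \times \textrm{average of $h^1$ on the $\ell\times\ell$ square centered at $z$}\Big)
\ee
This is a function of the arrows in the square. The chiral symmetry exchanges the two sublattices of faces, so it takes $\sV(z)$ to minus $\sV$ at the shifted point.

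\subsection{Chessboard estimates}

The gates are positive operators. So the measure is reflection positive across horizontal lines of vertices, and by rotation also across vertical lines. The reflections include a reversal of the arrows.

We use the chessboard estimate \cite{FILS} in the following form. Tile the torus by congruent rectangles bounded by such lines, with an even number in each direction and $k$ in all. For a function $F \geq 0$ of the arrows in one rectangle, let $\fz(F)$ be the $k^{th}$ root of the expectation of the product of all its mirror images. Then $\fz$ is monotone, subadditive and homogeneous, and for functions $F_j$ on distinct rectangles
\be
\Big\lan\prod_jF_j\Big\ran \leq \prod_j\fz(F_j)
\ee
We always let $\tau\to\infty$ and then $L\to\infty$, and $\fz$ denotes the upper limit.

\subsection{Statement of the theorem}

Let $\ga$ be a real function on the $B$-bonds. Define $S^\al(\ga) = \sum_y\ga(y)(S^\al_{2y-1}+S^\al_{2y})$ and
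\be
F_L(\ga) = \log\|M^\dag e^{S^3(\ga)}M\| - \log\|M\|^2
\ee
This is the energy gained in the background field $\ga$. For free massless fermions in a slowly varying field it is $\sum_y\ga(y)^2/4\pi$ to leading order.

Fix an even smooth cutoff $\chi$ which is supported in $(-\frac12,\frac12)$ and equals one near zero. For a large integer $\La$ put
\be \label{profile}
\phi(x) = \frac{\chi(x/\La)}{x+i} \hs \ga_*(x) = -2\,\im\phi(x) = \frac{2\chi(x/\La)}{1+x^2}
\ee
For an integer $R$ let $\ga_R(y) = R^{-1}\sum_k(-1)^k\ga_*(y/R-k\La)$. This is a row of bumps which are mirror images of each other. The running coupling is
\be
\bg(R) = 1-\lim_{L\to\infty}\frac{4\pi F_L(\ga_R)}{\sum_y\ga_R(y)^2}
\ee
The limit exists because cutting the chain changes $F_L$ by $\cO(1)$.

\begin{thm} \label{main}
Let $n\geq2$ and $0<\de<\frac12$, and let $\La$ be sufficiently large depending on $\de$. There are $\de_0>0$ and an integer $C$ such that the following holds for every $\nu$ as above. Let $\xi$ be the smallest positive integer such that $\bg(R)\geq\de$ for all $R\geq\xi$. Put $\ell=C\xi$, and let $L\to\infty$ through multiples of $8\ell$.
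\begin{enumerate}
\item (running of the coupling) The length $\xi$ is finite, and it tends to infinity as the support of $\nu$ shrinks to zero. We have $|\bg(\xi-1)|\leq\de$, and $\bg(R)\geq1-\de$ for $R\geq\ell$.
\item (mass gap) On the ring, in the sector with $L+q_i$ particles of flavor $i$,
\be
H\geq\frac{1}{2\ell}\max_i|q_i|-o(1)
\ee
where the error is uniform in $q$.
\item (chiral symmetry breaking) For all points $z,z'$
\be
\liminf_{L\to\infty}\ \re\big\lan\sV(z)\overline{\sV(z')}\big\ran_L\geq\frac12
\ee
\end{enumerate}
\end{thm}

\rem In physical units $\xi=1$ the lattice spacing is $\xi^{-1}$, and it goes to zero. The coupling at unit length is at most $\de$ in absolute value, which plays the role of the renormalization condition in \cite{DY}. The mass is at least $1/2C$ for all values of the cutoff. The third statement says that every infinite volume limit is a mixture of phases which are not invariant under the chiral symmetry.

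\section{Background fields}

\subsection{Crossing}

A \emph{block} consists of $N$ consecutive $B$-bonds, say on the sites $1,\dots,2N$. The sites $2,\dots,2N-1$ are \emph{inner}. Let $G=\sum_x\lfloor x/2\rfloor S^3_x$, summed over the block. A \emph{position operator} is a Hermitian operator $X$ on the block such that $X-G$ acts on the inner sites and conserves each flavor. For such operators we define $X_\pm$ using only the gates inside the block. Put
\be
D_\mu=e^{\mu X}e^{-\mu G} \hs {\cal C}(\mu,\mu')=e^{\mu X_-}e^{-\mu X_+}(D_\mu D_{\mu'}^{-1})_+
\ee
Let ${\cal C}_{tot}$ be the product of these operators over a tiling of the chain by blocks.

\begin{lem} \label{cross}
Suppose $\limsup_L L^{-1}\log(\|{\cal C}_{tot}(\mu,\mu')M\|/\|M\|)\leq k(\mu,\mu')$. Then for a field $\ga$ on the ring
\be
F_L(\ga)\leq\sum_yk(\ga(y),\ga(y+1))+\cO(1)
\ee
\end{lem}

\pr In $\textrm{Tr}(e^{S^3(\ga)}AB)^\tau$ the field couples to the upward flux of $S^3$ through the $B$-vertices. Rotate by $\pi/2$. We get the trace of a product over $y$ of transfer matrices on a ring of $\tau$ cells, in which the sideways flux through the $B$-vertices has the weight $e^{\ga(y)}$. Apart from the gate which closes the ring, the factor with $\mu=\ga(y)$ is $e^{\mu G'}M^\dag Me^{-\mu G'}$, where $G'=\sum_x\lfloor x/2\rfloor S^3_x$ is summed over the whole chain.

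Multiply this factor on the left by $D_\mu$, and on the right by $D_{\mu'}^{-1}$ with $\mu'=\ga(y+1)$, in every block. The trace is unchanged, and the factor becomes $M^\dag{\cal C}_{tot}M$. The closing gate changes its norm by a bounded factor. Estimate the trace by the dimension $4^{n\tau}$ times the product of the norms, and let $\tau\to\infty$.
\bigskip

For $N=1$ and $X=G$ the first order term of ${\cal C}$ is anti-Hermitian, so $\|{\cal C}\|\leq e^{C\mu^2}$. This gives the crude bound
\be \label{crude}
F_L(\ga)\leq C\sum_y\ga(y)^2+\cO(1) \hs |\ga|\leq1
\ee
More generally let $b$ be a function on the vertices of a rectangle. Let $\Phi(b)$ be the sum of $b$ times the flux of $S^3$, taken upward through $B$-vertices and sideways through $A$-vertices. Separate the two directions by the Schwarz inequality, and apply (\ref{crude}) to each row or column. This gives
\be \label{crude2}
\fz(e^{\Phi(b)})\leq\exp\Big(C\sum b^2\Big) \hs |b|\leq\tfrac12
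\ee
If $f$ is a fixed Lipschitz function of compact support, then $S^3(f(\cdot/R))$ at a single time can be written as $\Phi(b)$ with $b=\cO(R^{-1})$ on a square of side $\cO(R)$. To see this, spread it out over a time $R$ using the conservation of $S^3$.

\subsection{States of low energy}

We say that a state $\om$ of the infinite chain has \emph{energy density at most $e$} if it is a limit as $L\to\infty$ of states on open chains with $\lan H\ran\leq eL$, averaged over the translations by multiples of some period.

\begin{lem} \label{low} { \ }
\begin{enumerate}
\item Let $Z$ be Hermitian on a block of length $N$, with $\|Z\|,\|M^{-1}ZM\|\leq N\zeta$. Let $Z_{tot}$ be its sum over blocks. Then
\be
\limsup_LL^{-1}\log\big(\|e^{Z_{tot}}M\|/\|M\|\big)\leq N^{-1}\sup\om(Z)
\ee
where the supremum is over states of period $N$ and energy density at most $4\zeta$.
\end{enumerate}
Now let $\om$ have energy density at most $e$, and let $I$ be an interval whose length $l$ is a multiple of the period.
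\begin{enumerate}
\setcounter{enumi}{1}
\item If $F$ is a function of the charges $S^3$ on the $B$-bonds of $I$, then $\om(F)\leq\log\fz(e^F)+el^2$, with $\fz$ taken on $l\times l$ squares. The same bound holds for any $SU(2)$ rotation of $F$.
\item Let $K_m$ be finitely many even or odd operators with $\sum_mK_m^\dag K_m=1$. Let $U_m$ be even unitaries which commute with the rotations about an axis $\al$, and act as such a rotation on the right of $I$. Let $\ga_m$ be fields. Apart from these rotations all are supported well inside $I$. Suppose that whenever we place one of the $\ga_m$ on each translate of $I$, the resulting $F_L$ is at most the sum of the corresponding numbers $c_m$ plus $o(L)$. Then
\be \label{instr}
\om(\log{\cal K})\leq el \hs {\cal K}=\sum_me^{-c_m}K_{m,+}^\dag U_{m,+}^\dag e^{S^\al(\ga_m)}U_{m,+}K_{m,+}
\ee
\end{enumerate}
\end{lem}

\pr All three parts use the operator monotonicity of the logarithm.

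For part 1 let $\la(s)=\|e^{sZ_{tot}}M\|^2$. Then $\frac12(\log\la)'$ is the expectation of $Z_{tot}$ in a top eigenvector of $e^{sZ_{tot}}Te^{sZ_{tot}}$. Since $e^{sZ_{tot}}M=M\exp(sM^{-1}Z_{tot}M)$, this operator lies between $e^{-2\zeta L}T$ and $e^{2\zeta L}T$ for $0 \leq s \leq 1$. Taking logarithms shows that the eigenvector has $\lan H\ran\leq4\zeta L$.

For part 2 the chessboard estimate gives
\[
T^{l/2}e^{F_{tot}}T^{l/2}\leq\fz(e^F)^{L/l}e^{o(L)}\|T\|^l
\]
Hence $F_{tot}\leq(L/l)\log\fz(e^F)+lH+o(L)$. Also $H$ is $SU(2)$ invariant.

For part 3 choose an index $m$ on each translate of $I$. Let $K,U,\ga,c$ be the corresponding products and sums. We have
\[
e^{-c}K^\dag U^\dag M^\dag e^{S^\al(\ga)}MUK\leq e^{o(L)}\|T\|K^\dag K
\]
Sum over all choices. The left side becomes $M^\dag{\cal K}_{tot}M$, where ${\cal K}_{tot}$ is the product of the translates of ${\cal K}$. So ${\cal K}_{tot}\leq e^{H+o(L)}$, and (\ref{instr}) follows.

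\subsection{A special position operator}

Let $p(x)=x/2-1/4$ on the inner sites of a block, and $p(1)=0$, $p(2N)=N$. For an even or odd operator $O$ on the inner sites put $\Delta_O=O_+^\dag O_+-\re(O_-^\dag O_+)$. The following is proved in appendix \ref{A}.

\begin{lem} \label{position}
For each $N$ there is an $SU(n)$ invariant, number conserving unitary $\cU$ on the inner sites with the following property. Put $X^\al=\cU\sum_xp(x)S^\al_x\,\cU^\dag$ and $W^\al=\frac12[X^\al_+,X^\al_-]$. Then
\be \label{Wbound}
W^3\leq KN+\sum_O\Delta_O
\ee
in each of two cases:
\begin{enumerate}
\item $4\pi K=1+Cg+C/N$, and the sum is empty.
\item $4\pi K=1-g/2$, and the sum is finite. Here $\de_0$ is small and $N$ is large depending on $\nu$.
\end{enumerate}
\end{lem}

\section{The current algebra}

\subsection{Some definitions}

In this section $N$ and $K$ are fixed as in lemma \ref{position}. We consider a sequence of models with convergent gates, which is constant in the second case of the lemma. We also take a sequence of lattice spacings $a\to0$, and multiply all positions by $a$. Test functions are piecewise smooth and compactly supported, and they are continuous if they are differentiated.

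Tile the chain by blocks and extend $p(x)$ to a position function on the whole chain. For $u:\bbR\to SU(2)$ equal to one outside a bounded set, define
\be
U(u)=\cU_{tot}\Big(\bigotimes_xu(ap(x))\Big)\cU_{tot}^\dag
\ee
This is a representation of the group of such maps. Let $\rho^\al(f)$ be the generator corresponding to $f\tau^\al/2$. The two sites of an $A$-bond which joins two blocks have the same position, so $U(u)_\pm$ is a product over blocks. By polar decomposition
\be
U(u)_\pm=\hat U(u)e^{\mp\Theta(u)}
\ee
with $\hat U(u)$ unitary and $\Theta(u)$ Hermitian. Both $\Theta(u)$ and the current
\be
j^\al(f')=2a^{-1}\im\rho^\al(f)_+
\ee
are sums over blocks. They only see the gradient, so they are also defined when $u$ or $f$ tends to a different constant on the right.

An \emph{average} is an operator $a\sum_bZ_b(x_b)$, where $b$ runs over the blocks, $x_b$ is the position of $b$, and $Z(x)$ is a test function with values in the block operators. Averages are bounded, and they commute up to $\cO(a)$. An example is $w^\al(k)=a\sum_bk(x_b)W^\al_b$.

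On each block $u$ is constant up to $\cO(a)$. Expanding block by block we find the following relations, with errors in operator norm:
\be \label{relations}
\begin{split}
\hat U(u)\hat U(v)&=\hat U(uv)+\cO(a)\\
\Theta(uv)&=\Theta(v)+\hat U(v)^\dag\Theta(u)\hat U(v)+\cO(a^2)\\
2a^{-1}\Theta(e^{if\tau^\al/2})&=j^\al(f')+w^\al(f'^2)+\cO(a)
\end{split}
\ee
For general $u$, the operator $2a^{-1}\Theta(u)$ is $j(-iu^{-1}u')$ plus an average. Conjugation by $\hat U(u)$ rotates the test function of a current and adds an average. It takes averages to averages.

From now on we identify $\hat U$ with $U$, and $\re\rho_+$ with $\rho$. The infinitesimal form of the last rules is
\be \label{comm}
[\rho^\al(f),j^\beta(k)]=i\ep^{\al\beta\ga}j^\ga(fk)+w^{\al\beta}(f'k)
\ee
Here $w^{\al\beta}$ is the average of a fixed tensor, and $w^{33}=2iw^3$. The operator $\tilde\rho^\al(\ga)=S^\al(\ga(a\,\cdot))$ differs from $\rho^\al(\ga)$ by the average of a fixed vector with the profile $\ga'$.

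On the span of the $U(u)$ we define a derivation, which stands for $i[H,\cdot\,]$ in physical units, by
\be
\partial U(u)=2ia^{-1}U(u)\Theta(u)
\ee
Then $\partial\rho^\al(f)=j^\al(f')$.

We consider linear functionals $\om$ which are states on the algebra generated by the $U(u)$ and the averages, and which are also defined on words in the $U(u)$ containing one current. They should respect the above relations with the errors omitted. Let $\Om$ be the cyclic vector of $\om$. For $O,O'$ in the span of the $U(u)$ put
\be
\cE(O,O')=-i\om(O^\dag\partial O') \hs \cE(O)=\cE(O,O)
\ee
We call $\om$ \emph{admissible} if $\om(\partial O)=0$, if $\Om$ is in the domain of each $\rho^\al(f)$, if $w^\al(k^2)\leq K\int k^2$, and if for every axis $\al$ and all real $k,\ga$
\be \label{S}
\cE(O)+\om\Big(O^\dag\big[j^\al(k)+w^\al(k^2)-\tilde\rho^\al(\ga)\big]O\Big)+c(\ga)\om(O^\dag O)\geq0
\ee
Here $c(\ga)=C\int\ga^2$. In section \ref{flow} we require in addition that (\ref{S}) holds with
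\be \label{hyp}
c(\ga)=\frac{1-\de}{4\pi R}\int\ga_*^2 \qquad\textrm{ when }\ga(x)=R^{-1}\ga_*((x-x_0)/R),\quad R\geq1
\ee

\subsection{The basic inequality}

\begin{lem} \label{limit}
Take a sequence of lattice states with energy densities $o(a^2)$ and periods $\cO(a^{-1})$. Then every limit along an ultrafilter exists and is admissible. If $\bg(R)\geq\de$ for all $R\geq a^{-1}$, then (\ref{hyp}) holds as well.
\end{lem}

\pr The right side of (\ref{instr}) is $o(a)$ for intervals of fixed physical length. The field $a\ga(ay)$ may be given the number $c_m=a\,c(\ga)$. This follows from (\ref{crude}), and for (\ref{hyp}) it follows from the definition of $\bg$ and the chessboard estimate for columns.

\textbf{Part I.} We begin with some a priori bounds. By (\ref{crude2}) we have $\fz(e^{\la\tilde\rho^3(f)})\leq e^{C\la^2}$ for $|\la|\leq c/a$. For larger $\la$ this is trivial. A Gaussian integral over $\la$ bounds $\fz(\exp(\ep\tilde\rho^3(f)^2))$ for small $\ep$. So part 2 of lemma \ref{low} gives $\om(\rho^\al(f)^2)\leq C$.

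Write $j=j^\al(k)$, and let $U_\la$ be the twist about the axis $\al$ with gradient $\la k$. Using a single twist $U_{\pm1}$ in (\ref{instr}) gives $|\om(j)|\leq C$. Next use the twists $U_{\pm\la}$ with probability $p/2$ each, and no twist otherwise. Since $aj$ is bounded, a small $p$ depending on $\la$ gives
\be
\om(\cosh(\la aj)-1)\leq C\la^2a+o(a)
\ee
Here $\la$ is arbitrary. So for every $u$
\be \label{theta}
\|\Theta(u)\Om\|^2=\cO(a) \hs \|\Theta(u)^2\Om\|^2=o(a)
\ee
We have used that the three components of $\Theta$ commute up to $\cO(a)$. Thus words which are quadratic in the $\Theta$'s have expectation $\cO(a)$, and words of higher order have expectation $o(a)$.

Now take $K_\pm=\frac12(1\pm\theta U(u))$ with $|\theta|=1$, together with the twists $U_{\pm1}$. Then ${\cal K}$ is bounded above and below, and up to quadratic terms and $\cO(a)$ we have
\[
{\cal K}-1=-\Theta(u)-a\,\re(\theta jU(u))
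\]
Use $\log{\cal K}\geq({\cal K}-1)-C({\cal K}-1)^2$. We conclude that $|\om(jU(u))|\leq C$. So the limits exist, and by (\ref{theta}) the errors in (\ref{relations}) do not affect them.

\textbf{Part II.} Let $O$ be a finite combination of the $U(u)$. For small $p$ take $K_1=\sqrt p\,O$, with the twist $k$ and the field $\ga$. Take $K_0=1-\frac p2O^\dag O-C_0p^2$ with no twist and no field. For large $C_0$, the remainder $1-K_1^\dag K_1-K_0^2$ is $p^2$ times a Hermitian combination of unitaries in which the identity dominates. So it is a finite sum of terms $K_m^\dag K_m$ with $K_m=\cO(p)$ in the span of the $U(u)$. These also get no twist and no field.

For $K=\sum c_uU(u)$ put $\dot K=\sum c_uU(u)\Theta(u)$. Let $U$ be a twist and $\Theta=\Theta(U)$. Expansion to second order gives
\be
\begin{split}
&K_+^\dag U_+^\dag e^{a\tilde\rho}U_+K_+-\re(K_-^\dag K_+)\\
&\qquad=-2\re(K^\dag\dot K)-K^\dag(2\Theta-a\tilde\rho)K+2(\dot K+\Theta K)^\dag(\dot K+\Theta K)
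\end{split}
\ee
up to terms with expectation $o(a)$. The last term is nonnegative. Also $\sum_mK_{m,-}^\dag K_{m,+}=1$.

For Hermitian $K$ the operator $\dot K$ is anti-Hermitian to leading order. So by part I the indices $m\neq1$ contribute at least $-Cp^2a-o(a)$ to $\om({\cal K}-1)$. Also $\om(({\cal K}-1)^2)=\cO(p^2a)$. Divide (\ref{instr}) by $pa$, let $a\to0$, and then let $p\to0$. This gives (\ref{S}) with $\re\cE(O)$ in place of $\cE(O)$. The case $O=1+\ep U(u)$ with $k=\ga=0$ and small complex $\ep$ gives $\om(\partial U(u))=0$. Hence $\cE$ is Hermitian.

\textbf{Part III.} It remains to bound $w^\al$. By (\ref{Wbound}) it suffices to show that the average of $\Delta_O$ over an interval is nonpositive. In (\ref{instr}) do nothing with probability $\frac12$. With probability $\frac12$ apply the pair $\sqrt p\,O$, $(1-pO^\dag O)^{1/2}$ on every block of the interval. Then ${\cal K}=\frac12(1+e^\Sigma)$, where $\Sigma=\sum_b(p\Delta_{O,b}+\cO(p^2))$.

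The positive part of $\Sigma$ therefore has expectation at most $\log2+o(1)$. Multiply by $a/p$, let $a\to0$, and then let $p \to 0$. The positive part of the average annihilates $\Om$. The same holds for every rotation of $O$. The $U(u)$ only rotate the averages locally, so we have an operator inequality. This completes the proof.

\subsection{Estimates}

Let $\om$ be admissible. Let $\cD$ be the completion of the span of the $U(u)$ in the norm $\|O\|_1^2=\|O\Om\|^2+\cE(O)$. We write $f_R(x)=f(x/R)$.

\begin{lem} \label{apriori}
Every word in the $U(u)$ and the $\rho^\al(f)$ defines an element of $\cD$. Consider words of bounded length in which each factor is either a translate of a factor from a bounded family, or is $\rho^\al(f_R)$ with $f$ fixed. Their norms $\|\cdot\|_1$ are bounded uniformly in $R\geq1$, in the translations, and in $\om$.
\end{lem}

\pr Take $\ga=0$ in (\ref{S}) and optimize over the size of $k$. This gives
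\be \label{form}
|\om(O^\dag j^\al(k)O)|\leq2\sqrt K\,\|k\|_2\,\cE(O)^{\frac12}\|O\Om\|
\ee
So the currents are bounded forms on $\cD$. Then the $U(u)$ are bounded on $\cD$, and they are strongly continuous in smooth families.

Let $\rho=\rho^\al(f_R)$ and $F_t(x)=(2/\pi)^{1/4}e^{-(x-t)^2}$. By Plancherel's theorem and the last line of (\ref{relations}),
\[
\int\cE(F_t(\rho)O)dt=\cE(O)+\cO(R^{-1})\|O\Om\|^2
\]
Apply (\ref{S}) to $F_t(\rho)O$ with $k=0$. Take $\ga=\ep tR^{-1}f_R$ for $|t|\leq t_0$, and $\ga=0$ otherwise. Integrate over $t$ and let $t_0\to\infty$. For small $\ep$ we get
\be \label{second}
\|\rho O\Om\|^2\leq C\big(\|O\Om\|^2+R\,\cE(O)\big)
\ee

Now let $P$ be a polynomial in the $\rho^\al(f_R)$. We show by induction on the degree that $\|P\Om\|$ and $R\cE(P)$ are bounded. The first bound follows from (\ref{second}). In $\cE(P)=-i\om(P^\dag\partial P)$ move the current to the left end of $\partial P$ using (\ref{comm}). We get terms $\om(P^\dag j(k)P')$ with $\|k\|_2=\cO(R^{-1/2})$ and $P'$ of lower degree. We also get terms without a current, which are $\cO(R^{-1})$. By (\ref{form}) and polarization, $R\cE(P)\leq C+C(R\cE(P))^{1/2}$, which closes the induction.

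The same estimates hold uniformly when the generators are replaced by difference quotients of the unitary groups. This shows that the polynomials exist as limits in $\cD$. For a general word, commute the unitaries to the left and the factors $\rho^\al(f_R)$ to the right. Then continue the induction with $R=1$.
\bigskip

The constants grow at most exponentially in the number of unitary factors, so we may also use exponential series in them. Let $\cG$ be the set of translation invariant admissible functionals. By the uniform bounds it is compact and convex.

\subsection{Spatial means}

A \emph{local operator} is a combination or integral of words as in lemma \ref{apriori}, taken from a bounded family with supports in a bounded interval. We may insert in the words either one current or any number of averages. A \emph{corrector} is a Hermitian $SU(2)$ vector $Y^\al$ which is a local operator formed from the $U(u)$ alone. It is bounded.

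For local $Z$ with translates $Z_x$ put
\be
\lan Z\ran_k=R^{-1}\int k(x/R)Z_x\,dx
\ee
In operator identities, $\cO(R^{-1})$ now means $R^{-1}$ times an integral of translates of local operators from a bounded family, with bounded total weight. By lemma \ref{apriori} such terms have expectation $\cO(R^{-1})$ inside the words which we use. Operators with disjoint supports commute. So by Taylor's formula, for smooth $f$,
\be \label{slow}
[\lan Z\ran_k,\lan Y\ran_{k'}]=\cO(R^{-1}) \hs [\rho^\al(f_R),\lan Z\ran_k]=\lan[S^\al,Z]\ran_{fk}+\cO(R^{-1})
\ee
where $S^\al$ generates the global rotations.

\begin{lem} \label{means}
Let $\om\in\cG$ and let $Z$ be local. There is a bounded functional $\bar Z$ on $\cD$ with the following properties.
\begin{enumerate}
\item If $P,P'$ are fixed polynomials in the $\rho^\al(f_R)$ and in means of correctors, then as $R\to\infty$
\be
\om(P^\dag\lan Z\ran_kP')-\bar Z(P^\dag P')\int k\ \to\ 0
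\ee
\item $\bar Z=0$ if $Z=\partial Q$ or $Z=[S^\al,Z']$. In the second case $\|\lan Z\ran_k\Om\|\to0$ if $Z'$ contains no current. In particular $\om$ is $SU(2)$ invariant.
\item If $Z$ is Hermitian and $\om'(Z)\leq K'$ for all $\om'\in\cG$, then $\bar Z(P^\dag P)\leq K'\om(P^\dag P)$.
\end{enumerate}
\end{lem}

\pr Commute the current in $Z$ to the right end and use (\ref{form}). This shows that $P\mapsto\om(ZP)$ is bounded on $\cD$. Translations act unitarily on the dual of $\cD$. By the mean ergodic theorem, $P\mapsto\om(\lan Z\ran_kP)$ converges in norm to $\bar Z\int k$, where $\bar Z$ is translation invariant.

For Hermitian local $Q$ we have $\cE(Q)=\frac12\om(i[\partial Q,Q])$. By locality $\cE(\lan Q\ran_k)=\cO(R^{-1})$, and so $\bar Z=0$ for $Z=\partial Q$.

For $Z=[S^\al,Z']$ choose $f,k$ with $\int k=0$ and $\int fk=1$. For fixed $P$, by (\ref{slow}), $\bar Z(P)$ is the limit of $\om([\rho^\al(f_R),\lan Z'\ran_k]P)$. We may commute $\lan Z'\ran_k$ with $P$ up to $\cO(R^{-1})$. Both terms then tend to zero, since $\int k=0$ and $\rho^\al(f_R)P$ is bounded in $\cD$. If there is no current we can argue in the Hilbert space of $\om$, and allow averages in $P$. This proves part 2.

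For part 1 move $\lan Z\ran_k$ to the left using (\ref{slow}). The commutators vanish in the limit by part 2 and induction on the degree.

For part 3 fix $P$, and let $F_\la$ be the mean of the translates of $F=P^\dag P$ over $[0,\la]$. For a real polynomial $q$, the elements $q(F_\la)$ converge in $\cD$ as $\la\to\infty$. This follows from the mean ergodic theorem, lemma \ref{apriori}, and $\cE(F_\la)\to0$. Define
\[
\om_q(O)=\lim_\la\om(q(F_\la)Oq(F_\la))
\]
Apply (\ref{S}) to $Oq(F_\la)$. The terms containing $\partial F_\la$ vanish in the limit, so $\om_q$ is a nonnegative multiple of an element of $\cG$.

Put $m(q)=\lim\om(q(F_\la))$ and $\zeta(q)=\lim\om(Zq(F_\la))$. Since $F$ and $Z$ have bounded expectations on $\cG$,
\[
0\leq m(xq^2)\leq Cm(q^2) \hs 0\leq K'm(q^2)-\zeta(q^2)\leq Cm(q^2)
\]
So $m$ is a measure on $[0,C]$, and $K'm-\zeta$ has a nonnegative density with respect to it. Therefore $\bar Z(F)=\zeta(x)\leq K'm(x)=K'\om(F)$.

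\section{The flow} \label{flow}

In this section admissible functionals are required to satisfy (\ref{hyp}), and we assume
\be \label{Kcond}
4\pi K\leq1+\de/4
\ee
Lemma \ref{means} holds for this class with the same proof.

\begin{thm} \label{vanish}
Let $\La$ be sufficiently large depending only on $\de$. Then as $R\to\infty$
\be
\|\rho^\al(f_R)\Om\|\to0 \hs \|\lan Z\ran_k\Om\|\to0
\ee
uniformly over admissible functionals. Here $f,k$ are test functions, and $Z$ is any $SU(2)$ vector of averages.
\end{thm}

The proof occupies the rest of this section.

\subsection{Dressed currents}

For a corrector $Y$ define
\be
\begin{split}
\rho^\al_Y(f)&=\rho^\al(f_R)+\lan Y^\al\ran_{f'} \hs J^\al(k)=j^\al(k_R)+R\lan\partial Y^\al\ran_k\\
W_Y&=w^3(1_{[0,1]})+i[j^3(1),Y^3]+\frac i2\int[\partial Y^3_x,Y^3]\,dx
\end{split}
\ee
Inside a commutator, the test function $1$ is cut off outside the relevant support. We have $\partial\rho_Y^\al(f)=R^{-1}J^\al(f')$. Put $E(P)=R\,\cE(P)$. For real $f$ and any admissible $\om$, the formula $\cE(Q)=\frac12\om(i[\partial Q,Q])$ and the identity $\om(\partial O)=0$ give
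\be \label{fsum}
E(\rho^3_Y(f))=\om(\lan W_Y\ran_{f'^2})+\cO(R^{-1})
\ee
So $\om(W_Y)\geq0$ on $\cG$. Define the stiffness
\be
K_Y=\max_{\om\in\cG}\om(W_Y) \hs K_*=\inf_YK_Y\leq K
\ee
Our goal is $K_*=0$.

\begin{lem} \label{dressed}
Let $\om\in\cG$, and let $P$ be a fixed polynomial in the $\rho^\al_Y(f)$ with smooth test functions. As $R\to\infty$,
\be \label{SY}
E(P)+\om\big(P^\dag[J^3(k)-\rho^3_Y(\ga)]P\big)+\Big(K_Y\int k^2+c\Big)\|P\Om\|^2\geq o(1)
\ee
Here either $\ga=0$ and $c=0$, or $\ga=\ga_*$ and $c=(1-\de)\int\ga_*^2/4\pi$. If $K_Y\leq K+1$, then $\limsup_RE(P)$ has a bound independent of $Y$.
\end{lem}

\pr Apply (\ref{S}) to $e^{iQ}P$ with $Q=\lan Y^3\ran_k$, the twist $R^{-1}k_R$, and the field $R^{-1}\ga(\cdot/R)$. Expand the conjugation by $e^{iQ}$ in commutators. Each commutator of $Q$ with a spatial mean gains a factor $R^{-1}$. The same holds for the commutator with $\rho^3$, because $Y^3$ commutes with $S^3$. So up to $\cO(R^{-2})$, the energy and the twist terms add up to
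\[
\cE(P)+R^{-1}\om\big(P^\dag[J^3(k)+\lan W_Y\ran_{k^2}]P\big)
\]
By lemma \ref{means} we can replace $\lan W_Y\ran_{k^2}$ by its upper bound $K_Y\int k^2$. We can also replace $\tilde\rho^3$ by $\rho^3_Y$, since they differ by the mean of a vector. This gives (\ref{SY}).

By (\ref{comm}) and Taylor's formula,
\be \label{commY}
[\rho_Y^\al(f),J^\beta(k)]=i\ep^{\al\beta\ga}J^\ga(fk)+\lan Z^{\al\beta}\ran_{f'k}+\cO(R^{-1})
\ee
Here $Z^{\al\beta}$ is a local tensor, and $Z^{33}=2iW_Y-\partial[Y^3,\rho^3(x)]$. So by lemma \ref{means}, $\bar Z^{\al\beta}=2i\de^{\al\beta}\bar W_Y$, and this form is bounded by $2K_Y$. As in (\ref{form}), the case $\ga=0$ of (\ref{SY}) gives
\be \label{formY}
|\om(P^\dag J^\al(k)P)|\leq2\sqrt{K_Y}\,\|k\|_2\,E(P)^{\frac12}\|P\Om\|+o(1)
\ee
The upper limit of $\|P\Om\|$ does not depend on $Y$, since $\|\lan Y\ran\Om\|\to0$. Now repeat the induction in lemma \ref{apriori}, using (\ref{commY}) and (\ref{formY}). This bounds $E(P)$.

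\subsection{The stiffness vanishes}

For a corrector $Q$ we have
\be
\om(W_{Y+sQ})=\om(W_Y)+s\,\om(i[J^3(1),Q^3])+s^2\int\re\cE(Q^3_x,Q^3)\,dx
\ee
The last integral is nonnegative, since it is the limit of $\cE(\int_0^\la Q^3_xdx)/\la$. So $\om(W_Y)$ is convex in $Y$, and it is affine and continuous in $\om$. By the minimax theorem \cite{Sion} there is $\om\in\cG$ with $\om(W_Y)\geq K_*$ for all $Y$. We fix this $\om$.

Given a small $\ep>0$, choose $Y$ with $K_Y\leq K_*+\ep$. For $Q$ supported in an interval of length $\cO(R)$, the integrand above vanishes unless $|x|=\cO(R)$. Therefore
\be \label{opt}
|\om([J^3(1),Q^3])|^2\leq C\ep\,E(Q^3)
\ee
Approximate generators by difference quotients, and project onto vectors by integrating over $SU(2)$. Then (\ref{opt}) extends to vectors $Q$ which are polynomials in the $\rho_Y$. From now on we drop the subscript from $\rho_Y$.

Let $\psi$ be either $\phi$ or $\bar\phi$, with $\phi$ as in (\ref{profile}). We take
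\be
Q^\al=\rho^\al(\bar\psi)\sum_\beta\rho^\beta(\psi)^2
\ee
By lemma \ref{dressed}, $\limsup E(Q^\al)$ is bounded independently of $\ep$. Compute the commutator of $J^1(1)$ with $Q^1$ from (\ref{commY}). The tensor terms have profiles with integral zero, so they vanish in the limit. The terms $\beta=2,3$ contribute equally. So by $SU(2)$ invariance, (\ref{opt}) becomes
\be \label{anti}
\limsup_R\Big|\om\Big(\rho^1(\bar\psi)\{J^3(\psi),\rho^2(\psi)\}\Big)\Big|\leq C\sqrt\ep
\ee
The same expression with $\rho^3$ in place of $J^3$ is exactly zero. Indeed a rotation by $\pi/2$ about the first axis changes its sign.

The trial operator in (\ref{SY}) is
\be
P=\rho^1(\psi)+i\rho^2(\psi)
\ee
Let ${\cal V}$ stand for $\rho$ or $J$. By $SU(2)$ invariance, $\om(P^\dag{\cal V}^3(\psi)P)=2i\,\om(\rho^1(\bar\psi){\cal V}^3(\psi)\rho^2(\psi))$. Split the last two factors into an anticommutator and a commutator. The commutator is $-i{\cal V}^1(\psi^2)$ plus terms which vanish in the limit. Taking imaginary parts we find
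\be \label{three}
\om(P^\dag{\cal V}^3(\im\psi)P)=\im\om(\rho^1(\bar\psi){\cal V}^1(\psi^2))+\cO(\sqrt\ep)+o(1)
\ee

Without the cutoff in (\ref{profile}) we would have $\psi^2=-\psi'$. This is the reason for the choice of $\phi$. Write $\ep_\La$ for quantities which tend to zero as $\La\to\infty$, uniformly in everything else. Then $\|\psi^2+\psi'\|_2=\ep_\La$, and $\int(\im\phi)^2$ and $\int|\phi'|^2$ are both $\pi/2+\ep_\La$.

First take ${\cal V}=J$. We have $\im\om(\rho^1(\bar\psi)J^1(\psi'))=E(\rho^1(\psi))=\frac12E(P)$. Let $E_2$ be the sum of $E(P)$ over the two choices of $\psi$. By (\ref{fsum}),
\be \label{E2}
E_2=4\om(W_Y)\int|\phi'|^2+o(1)\geq(2\pi-\ep_\La)K_*+o(1)
\ee
Apply (\ref{formY}) to $\rho^1(\psi)+s$ with a large constant $s$. This shows that replacing $\psi^2$ by $-\psi'$ in (\ref{three}) costs at most $\ep_\La(K_YE_2)^{1/2}$. Hence
\be \label{Jpart}
\sum_\psi\om(P^\dag J^3(\im\psi)P)=-\Big(\frac12+\ep_\La\Big)E_2+\cO(\sqrt\ep)+o(1)
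\ee

Next take ${\cal V}=\rho$. Here the corrector plays no role in the limit. Write $f(x)=\int\hat f(q)e^{iqx}dq$. By translation invariance there are even measures $\si_R$ such that
\[
\om(\rho^1(\bar f_R)\rho^1(f_R))=\int|\hat f|^2d\si_R
\]
for the undressed generators. They are rescalings of one another. By (\ref{second}), $n(R)=\int_0^\infty e^{-2q}d\si_R(q)$ is bounded, and the measures have uniformly polynomial growth.

Let $R\to\infty$ along a sequence on which $n(R)$ tends to its upper limit $n_*$ and $\si_R$ tends to a measure $\si$. Then $\la^2\int_0^\infty e^{-2\la q}d\si\leq n_*$ for all $\la>0$, with equality at $\la=1$. Differentiating at $\la=1$ gives
\be
\int_0^\infty qe^{-2q}d\si=\int_0^\infty e^{-2q}d\si=n_*
\ee
The inequality also gives $\si([0,q])\leq e^2n_*q^2$. Now $1/(x+i)$ has the Fourier transform $-ie^{-q}1_{q>0}$. So for both choices of $\psi$, (\ref{three}) yields
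\be \label{rhopart}
\|P\Om\|^2\to(2+\ep_\La)n_* \hs \om(P^\dag\rho^3(\ga_*)P)\to(2+\ep_\La)n_*
\ee

Finally use (\ref{SY}) with $\ga=\ga_*$ and $k=(2+\de/4)\,\im\psi$, and sum over $\psi$. Here $c=\frac12(1-\de)+\ep_\La$. By (\ref{Jpart}) and (\ref{rhopart}),
\be
\Big(\frac\de8-\ep_\La\Big)E_2\leq4n_*\left[\frac{4\pi K_Y}2\Big(1+\frac\de8\Big)^2+\frac{1-\de}2-1+\ep_\La\right]+C\sqrt\ep+o(1)
\ee
By (\ref{Kcond}) the bracket is negative if $\La$ is large depending on $\de$ and $\ep$ is small. So (\ref{E2}) gives $K_*\leq C\sqrt\ep$. Since $\ep$ is arbitrary, $K_*=0$.

\subsection{Completion of the proof of theorem \ref{vanish}}

Take any sequence $R\to\infty$ and any admissible $\om_R$. Average the translates of $\om_R$ with a weight $k(x/R)\geq0$. Every limit point of these averages is a multiple of an element of $\cG$.

Let $Z$ be a vector without a current. Up to $\cO(\la/R)$, the mean $\lan Z\ran_k$ is a mean of means over intervals of length $\la$. So part 2 of lemma \ref{means}, applied to the limit point, gives $\|\lan Z\ran_k\Om\|\to0$. This is the second assertion, and it also applies to correctors.

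Choose $Y$ with $K_Y\leq\ep$. By (\ref{fsum}), $E(\rho^\al_Y(f))\leq C\ep$ for large $R$. Apply (\ref{S}) to $O=1\pm\rho^\al_Y(f)$ with $k=0$ and $\ga=\pm\la R^{-1}f_R$, and add the two inequalities. With lemma \ref{apriori} this gives
\[
\la\|\rho^\al(f_R)\Om\|^2\leq C\ep+C\la^2+o(1)
\]
Take $\la=\sqrt\ep$. This proves the first assertion.

\section{Return to the lattice} \label{return}

Let $\cN$ be one of two kinds of families of measures $\nu$. It is either the set of all $\nu$ with a given small $\de_0$, with $N,K$ as in the first case of lemma \ref{position}, or a single $\nu$, with $N,K$ as in the second case. We say that a field $\ga$ has the \emph{envelope} $\eta$ if $|\ga(y)|\leq\eta(y)$ and $|\ga(y+1)-\ga(y)|\leq\eta(y)^2$.

\begin{prop} \label{start}
For every $\ep>0$ there is $\eta_*>0$ such that for $\nu\in\cN$ and fields with an envelope $\eta\leq\eta_*$
\be
F_L(\ga)\leq\sum_y\big(K\ga(y)^2+\ep\eta(y)^2\big)+\cO(1)
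\ee
\end{prop}

\pr Use lemma \ref{cross} with $X=X^3$. For $|\mu|\leq\eta$ and $|\mu-\mu'|\leq\eta^2$ we have
\[
{\cal C}^\dag{\cal C}=e^{2Z}+\cO(\eta^3) \hs Z=\mu^2W^3+(\mu-\mu')\re(X-G)_+
\]
By part 1 of lemma \ref{low} it suffices to estimate $\om(Z)$ in states of energy density $\cO(\eta^2)$.

Take any sequence of such states with $\eta\to0$, and let $a\to0$ with $\eta=o(a)$. By lemma \ref{limit} we get an element of $\cG$, without (\ref{hyp}). In this limit $\om(W^3)\leq KN$. Also $\om((X-G)_+)=0$ by lemma \ref{means}, since $X-G$ is a component of a vector. This gives the result.
\bigskip

Next we need a criterion for pinning. Let $h=\frac12(h^1-h^2)$, which takes values in $\frac12\bbZ$. Let $\bar h_1,\bar h_2$ be its means over two disjoint intervals $I_1,I_2$ of a row of faces between $B$-vertices. Then $v_m=e^{4\pi i\bar h_m}$ is a unitary supported in $I_m$. We have $v_1v_2^{-1}=e^{iS^3(f)}$, where $f$ is piecewise linear and compactly supported. Let $\tilde f$ be a Lipschitz function which is $\pi$ on $I_1$ and zero on $I_2$.

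\begin{lem} \label{pin}
In any state,
\be
\om(\sin^24\pi\bar h_1)\leq\|(e^{iS^3(f)}-1)\Om\|+\|(e^{iS^1(\tilde f)}-1)\Om\|
\ee
\end{lem}

\pr Let $s_m=\im v_m$. The first norm bounds $\|(s_1-s_2)\Om\|$. Conjugation by $e^{iS^1(\tilde f)}$ changes the sign of $s_1$ and fixes $s_2$. So the second norm bounds $|\om(s_1s_2)|$.
\bigskip

The edges fall into four classes, according to their position at a $B$-vertex. For a square, let $d$ be the sum over the four classes of the absolute value of the mean of $S^3$ on that class.

\begin{prop} \label{small}
Assume (\ref{Kcond}), and let $\La$ be as in theorem \ref{vanish}. For every $\ep>0$ there are $C$ and $R_0$ with the following property. Suppose that $\nu\in\cN$, that $R\geq R_0$, and that $\bg(R')\geq\de$ for all $R'\geq R$. Then for fields with an envelope $\eta\leq1/CR$
\be \label{smallF}
F_L(\ga)\leq\ep\sum_y\eta(y)^2+\cO(1)
\ee
Moreover $\fz(e^{d/\ep})\leq2$ on squares of side at least $CR$.
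\end{prop}

\pr Otherwise there is a sequence of counterexamples with $R,C\to\infty$. We can assume that the gates converge. Put $a=1/R$.

We use lemma \ref{cross} with blocks of the new length $N'=rR$, where $r$ will be large and fixed. On such a block
\[
(G/N')_\pm=\bar h+\Delta_\pm
\]
Here $\bar h$ is a mean height as in lemma \ref{pin}, up to sign and modulo $\frac12$. Also $\Delta_\pm=B^{\pm1/2}\Delta B^{\mp1/2}$, where $\Delta$ is the mean of $S^3$ over the right ends of the $B$-bonds. The operator $\bar h$ commutes with $\Delta_\pm$, and $\|[\Delta_+,\Delta_-]\|\leq C/N'$.

Let $\ep'>0$. By theorem \ref{vanish}, lemma \ref{limit} and lemma \ref{pin}, we can choose $r$ so that
\be \label{pinned}
\limsup\ \Big(\om(\sin^24\pi\bar h)+\|\Delta_+\Om\|^2+\|\Delta_-\Om\|^2\Big)\leq\ep'
\ee
for every sequence of states of period $N'$ and energy density $o(a^2)$. Take the position operator
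\be
X=N'\Psi(G/N') \hs \Psi(x)=x-\frac{\sin8\pi x}{8\pi}
\ee
The difference $X-G$ acts on the inner sites, because the last site contributes a half integer to $G/N'$.

In each eigenspace of $\bar h$, the exponents in ${\cal C}$ are entire functions of the bounded operators $\Delta_\pm$, with uniform bounds on their nonconstant terms. Every commutator of such functions is $\cO(1/N')$. So the Baker-Campbell-Hausdorff formula gives ${\cal C}^\dag{\cal C}=e^{2Z}+\cO(N'^2\eta^3)$, where
\be
\begin{split}
Z&=\tfrac12(N'\mu)^2\big[\Psi(\bar h+\Delta_+),\Psi(\bar h+\Delta_-)\big]\\
&\quad-N'(\mu-\mu')\,\re\frac{\sin8\pi(\bar h+\Delta_+)}{8\pi}
\end{split}
\ee
The commutator equals $\Psi'(\bar h+\Delta_+)[\Delta_+,\Delta_-]\Psi'(\bar h+\Delta_-)+\cO(N'^{-2})$, and $\Psi'(x)=2\sin^24\pi x$.

We have $\|Z\|\leq CN'\eta^2$. The same bound holds for $M^{-1}ZM$, since conjugation by $M$ changes $\bar h$ and $\Delta_\pm$ only by sums of local terms with coefficients $\cO(1/N')$. So the states in part 1 of lemma \ref{low} have energy density $\cO(\eta^2)=o(a^2)$. By (\ref{pinned}) they satisfy $\om(Z)\leq C\sqrt{\ep'}N'\eta^2$. For small $\ep'$, lemma \ref{cross} now gives (\ref{smallF}) far out in the sequence.

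For the second statement, insert $\exp(sN'\Delta^2)$ on every block and on both sides of every layer $B$. Do the same for the left ends of the bonds. This replaces $M$ by $e^{Z_+}M$, where $Z_+$ is the sum of the operators $sN'\Delta_+^2$ and their analogues for the left ends. For $s=o(a^2)$, lemma \ref{low} and (\ref{pinned}) show that the free energy per cell changes by at most $C\ep's$. Now use $|\Delta|\leq\sqrt{\ep'}+\Delta^2/\sqrt{\ep'}$. On squares of side $l\geq CR$ this gives $\fz(e^{d/\ep})\leq\exp(C\sqrt{\ep'}/\ep+o(1))$. So both statements hold far out in the sequence, which is a contradiction.

\section{Mass gap and symmetry breaking}

\subsection{Bad squares}

Assume the conclusions of proposition \ref{small} with a small $\ep$. Let $\ell$ be a large even multiple of $R$. The seminorm $\fz$ now refers to squares of side $4\ell$.

Consider fields $\ell^{-1}b(\cdot/\ell)$, where $b$ runs over a fixed uniformly bounded family which is precompact in $L^2$. Write $b$ as a smooth function supported inside the square plus a remainder which is small in $L^2$. Use (\ref{smallF}) in rows and columns for the smooth part, and (\ref{crude2}) for the remainder. If $\ep$ is small and $\ell/R$ is large, we get
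\be \label{linear}
\fz(e^{\Phi})\leq2
\ee
for all these fields. The family may be multiplied by any large constant. So the event that such a flux exceeds a fixed positive number has a seminorm as small as we like.

For $z\in\ell\bbZ^2$ let $H_z$ be the mean of $h$ over the $\ell\times\ell$ square at $z$, using the faces between $B$-vertices. Let $\bar h(t)$ be the mean over the row $t$ of this square. The differences $H_z-H_{z'}$ for neighbors, the differences $H_z-\bar h(t)$, and the charges in lemma \ref{pin} are all fluxes of the above kind.

We claim that for any fixed $\la$ we can also arrange
\be \label{pinz}
\fz\Big(\exp\Big[\frac\la\ell\sum_t\sin^24\pi\bar h(t)\Big]\Big)\leq2
\ee
By part 1 of lemma \ref{low} it suffices to show that $\om(\sin^24\pi\bar h)$ is small in states of energy density at most $C\la/\ell^2$. Let $F$ be $\la'$ times the indicator of the event that one of the two charges in lemma \ref{pin}, taken along the third axis, exceeds $1/\la'$ in absolute value. By (\ref{linear}) we can arrange $\fz(e^F)\leq2$. By part 2 of lemma \ref{low} the event has probability at most $(\log2+C\la)/\la'$, and so does its rotation to the first axis. For large $\la'$, lemma \ref{pin} proves the claim.

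Reversing the arrows of the second flavor takes $h$ to $h'=\frac12(h^1+h^2)$. So all these estimates also hold for $h'$. Call $z$ \emph{good} if for both $h$ and $h'$
\be
|H_z-H_{z'}|\leq\tfrac1{100}\textrm{ for all neighbors }z' \qquad \textrm{dist}(H_z,\tfrac14\bbZ)\leq\tfrac1{100} \qquad d\leq\tfrac1{100}
\ee
Otherwise $z$ is \emph{bad}. For every $t$, the distance of $H_z$ from $\frac14\bbZ$ is at most $|H_z-\bar h(t)|+|\sin4\pi\bar h(t)|$. Average this over $t$. Then (\ref{linear}), (\ref{pinz}) and proposition \ref{small} show that the seminorm of the bad event is arbitrarily small. Put
\[
F_z=1_{z\textrm{ bad}}\exp\Big(\sum_{z'}(1+|H_z-H_{z'}|)\Big)
\]
By the Schwarz inequality and (\ref{crude2}) we can fix $\ep$ and $\ell/R$ so that
\be \label{criterion}
\fz(F_z^{16})^{1/16}\leq\kappa
\ee
where $\kappa$ is as small an absolute constant as we need. Apply H\"older's inequality to the sixteen tilings by squares of side $4\ell$. For large $L$ and any set $\Sigma\subset\ell\bbZ^2$ this gives
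\be \label{peierls}
\Big\lan\prod_{z\in\Sigma}F_z\Big\ran\leq(2\kappa)^{|\Sigma|}
\ee

\subsection{The gap}

Round $H_z$ to the nearest point of $\frac14\bbZ$, and let $k$ be the gradient of the result on the grid $\ell\bbZ^2$. On the $L\times\tau$ torus this is a closed one-form. Its horizontal period is the total charge $q=\frac12(q_1-q_2)$. So the sum of $k$ over all horizontal edges is $q\tau/\ell$.

If $k\neq0$ on an edge then both endpoints are bad. Split the support of $k$ into components, joining edges which share a plaquette. The restriction of $k$ to each component is closed. For $\tau\geq L$, a component with fewer than $L/2\ell$ edges is contractible, and it contributes zero to the sum.

Therefore $e^{|q|\tau/\ell}\leq\sum_\Sigma\prod_{z\in\Sigma}F_z$. Here $\Sigma$ runs over the unions, possibly empty, of disjoint connected sets which each have at least $L/8\ell$ points. Diagonal neighbors count as connected. There are at most $C^m$ connected sets of size $m$ through a given point. So (\ref{peierls}) gives
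\be
\big\lan e^{|q|\tau/\ell}\big\ran\leq\exp\big(CL\tau\ell^{-2}e^{-L/8\ell}\big)
\ee
Letting $\tau\to\infty$, we get $H\geq|q|/\ell-o(1)$. The same holds for $q=\frac12(q_1+q_2)$, and for every pair of flavors. This gives
\be \label{gap}
H\geq\frac1{2\ell}\max_i|q_i|-o(1)
\ee
The argument used only (\ref{criterion}).

\subsection{Long range order}

First let $z,z'\in\ell\bbZ^2$. By (\ref{peierls}) and the usual counting of contours, they are joined by a path of good points with probability close to one as $L\to\infty$. Along such a path the rounded values of $H_z$ are constant for both $h$ and $h'$.

We have $h^1=h+h'$. The mean of $h^1$ over all faces differs from its mean over one sublattice by at most the sum of the two quantities $d$, up to $\cO(1/\ell)$. So the phases of $\sV(z)$ and $\sV(z')$ differ by at most $2\pi/10$.

For a general pair take the grid through $z$, and compare $z'$ with the nearest grid point. This requires only a bounded number of further events of small probability, which are controlled by (\ref{linear}) and proposition \ref{small}. Thus
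\be \label{order}
\liminf_L\ \re\big\lan\sV(z)\overline{\sV(z')}\big\ran_L\geq\frac12
\ee

\subsection{Proof of theorem \ref{main}}

We first show that $\xi$ is finite. Fix $\nu$ and use the second case of lemma \ref{position}. For any $\La$, the field $\ga_R$ has an envelope $\cO(1/R)$. So proposition \ref{start} gives $\bg(R)\geq g/4$ for large $R$. Apply proposition \ref{small} with $g/4$ in place of $\de$, and with the corresponding $\La$. Then (\ref{smallF}) holds for every $\ep$ when the envelope is small enough. Hence $\liminf\bg(R)\geq1$ for every $\La$, and $\xi<\infty$.

For the uniform statements use the first case of lemma \ref{position}. Choose $N$ large and $\de_0$ small so that (\ref{Kcond}) holds. Proposition \ref{small} applies with $R=\max(\xi,R_0)$, and its constants do not depend on $\nu$. So for $\ell=C\max(\xi,R_0)$ we have (\ref{criterion}), (\ref{gap}) and (\ref{order}). Also $\bg(R)\geq1-\de$ for $R\geq\ell$, by (\ref{smallF}).

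Suppose that $\xi$ stayed bounded along a sequence with $\de_0\to0$. The vertex weights differ from those at $g=0$ by factors $e^{\cO(\de_0)}$. So $\fz$ differs from its value at $g=0$ by a factor $e^{\cO(\de_0\ell^2)}$. Then the free model would satisfy (\ref{criterion}) with $2\kappa$, and hence (\ref{gap}). This is false, since there one can add a particle at an energy $\cO(1/L)$. So $\xi\to\infty$.

Decreasing $\de_0$ we can therefore assume $\xi>R_0$, so that $\ell=C\xi$. Finally $\bg(\xi-1)<\de$ by the definition of $\xi$. Since $\xi$ is large, proposition \ref{start} and (\ref{Kcond}) give $\bg(\xi-1)\geq-\de$. This completes the proof.

\begin{appendix}

\section{The stiffness at weak coupling} \label{A}

We prove lemma \ref{position}. At $g=0$ the operators $A,B$ are, up to constants, the second quantizations of
\[
{\sf a}=e^{s\si_1} \hs {\sf b}=e^{s(\si_1\cos k+\si_2\sin k)} \hs \sinh s=1
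\]
Here $k$ is the momentum of a cell. Put $k=\pi+p$. A computation gives ${\sf t}={\sf a}^{1/2}{\sf b}\,{\sf a}^{1/2}=e^{E{\sf n}}$, where
\be
E(p)=2\,\textrm{arcsinh}\sin\frac p2 \hs {\sf n}(p)=\frac{\sqrt2\,\si_1\sin\frac p2-\si_2\cos\frac p2}{(1+\sin^2\frac p2)^{1/2}}
\ee
The free vacuum $\om_0$ fills the band ${\sf n}=1$ for $0<p<2\pi$. On this interval $E''<0$, and $E'(0)=1=-E'(2\pi)$.

Multiplication by $x/2-1/4$ is a first order differential operator in $p$. It commutes with ${\sf n}_0=\si_1\sin\frac p2-\si_2\cos\frac p2$, since the eigenspaces of ${\sf n}_0$ are those of the translation by one site. We have ${\sf n}=e^{i\vartheta}{\sf n}_0e^{-i\vartheta}$, where $\vartheta$ is $\si_3$ times a periodic real analytic function. So ${\sf x}=e^{i\vartheta}(x/2-1/4)e^{-i\vartheta}$ commutes with ${\sf n}$, and it acts as a derivative in each band.

On the infinite chain let $X$ be the second quantization of $\frac12\tau^3\otimes{\sf x}$. Then $\frac12[X_+,X_-]$ is the sum of the translates of a quasi-local density with exponential tails. By (\ref{V}) this density has the form
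\be
W=W^{(0)}+gW^{(1)}+\cO(\de_0^2g)
\ee

On a block we restrict $\vartheta$ to the inner sites, and let $\cU$ be the second quantization of $e^{i\vartheta}$. Then $W^3$ differs from the sum of $N$ translates of $W$ by a bounded operator. A product of copies of a block state is periodic. So the top eigenvalue of a sum of $N$ translates of a density is at most $N$ times its maximum over translation invariant states, plus $\cO(1)$.

Write ${\sf b}^{1/2}{\sf a}^{1/2}={\sf v}\,{\sf t}^{1/2}$ with ${\sf v}$ unitary. At $g=0$ we have $X_\pm=X'\pm i{\cal J}$. Here $X'$ has the symbol $\frac12\tau^3\otimes{\sf v}{\sf x}{\sf v}^\dag$, and ${\cal J}$ has the symb$\pm\frac14\tau^3\otimes E'{\sf v}{\sf n}{\sf v}^\dag$. So $W^{(0)}$ is a bilinear with the symbol $\frac18|E''|\,{\sf v}{\sf n}{\sf v}^\dag$ for each of the two flavors. By the Pauli principle its expectation in any translation invariant state is at most
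\be \label{pauli}
\om_0(W^{(0)})=\frac14\int_0^{2\pi}|E''|\,\frac{dp}{2\pi}=\frac1{4\pi}
\ee
This proves the first case of the lemma.

For the second case let ${\cal S}$ be the set of translation invariant states with $\om(\Delta_O)\leq0$ for all local $O$, even or odd. These states satisfy $\|O_+\Om\|\leq\|O_-\Om\|$. As $\de_0\to0$, every limit point of ${\cal S}$ satisfies this inequality for the free model. Take $O_+$ to be an annihilation operator for a quasi-particle and iterate. This shows that $O_+\Om=0$, so the limit point is $\om_0$. Hence
\be
\sup_{\cal S}\om(W)\leq\frac1{4\pi}+g\,\om_0(W^{(1)})+o(g)
\ee
By the minimax theorem, the left side is the infimum over finite sums $\sum\Delta_O$ of the maximum of $\om(W-\sum\Delta_O)$ over all translation invariant states. So the second case follows, for large $N$, once we show that
\be \label{first}
\om_0(W^{(1)})=-\frac1{2\pi^2}
\ee
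Indeed this gives $4\pi\sup_{\cal S}\om(W)\leq1-2g/\pi+o(g)$, and $2/\pi>1/2$.

To first order in $g$, the operator $M$ is multiplied on the left by $1+g\sum_y\Xi_y$. Here $\Xi=\frac12(V_B+(V_A)_+)$, and $V_A,V_B$ are the operators (\ref{V}) on the two kinds of bonds. Therefore
\[
\om_0(W^{(1)})=\re\om_0([[\Xi,X_+],X_-])
\]
The operators ${\cal J}$ and $[{\cal J},X']$ commute with the free transfer matrix and leave $\om_0$ invariant. So we can replace $X_\pm$ by $X'$. The result is $-\frac{d^2}{d\theta^2}\om_\theta(\Xi)$ at $\theta=0$, where $\om_\theta$ is $\om_0$ transformed by $e^{i\theta X'}$. In $\om_\theta$ the filled band is shifted by $\pm\theta/2$ for the flavors $1,2$. By the diagonal shift the two terms of $\Xi$ have the same expectation, so it suffices to consider an $A$-bond.

Suppose a flavor fills the band ${\sf n}=1$ for $\theta<p<\theta+2\pi$. Its one particle density matrix on an $A$-bond is $\frac12(1+\zeta_1\si_1+\zeta_2\si_2)$, where
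\[
\zeta_1=\frac{2\sqrt2}\pi\arcsin\frac{\cos(\theta/2)}{\sqrt2}=\frac1{\sqrt2}+\cO(\theta^2) \hs \zeta_2=\frac2\pi\,\textrm{arcsinh}\sin\frac\theta2
\]
Its hopping operator $t$ has $\lan t\ran=\zeta_1$ and $\lan t^2\ran=\frac12(1+\zeta_1^2+\zeta_2^2)$. Since $\lan\sqrt2\,t-1\ran=\cO(\theta^2)$, the terms of $V$ which involve two different flavors contribute $\cO(\theta^4)$. The term of $V$ which involves only this flavor is $\frac12(2t^2-\sqrt2\,t-1)$. Its expectation is
\[
\frac12\Big(\big(\zeta_1-\tfrac1{\sqrt2}\big)^2+\zeta_2^2-\frac12\Big)=-\frac14+\frac{\theta^2}{2\pi^2}+\cO(\theta^4)
\]
Adding the two flavors with the shifts $\pm\theta/2$ gives $\om_\theta(\Xi)=\om_0(\Xi)+\theta^2/4\pi^2+\cO(\theta^4)$. This proves (\ref{first}).

\end{appendix}

\begin{thebibliography}{99}

\bibitem{AGL} M. Aizenman, S. Goldstein, J. Lebowitz, Bounded fluctuations and translation symmetry breaking in one-dimensional particle systems, J. Stat. Phys. 103 (2001), 601.

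\bibitem{DdV} C. Destri, H. de Vega, Light-cone lattice approach to fermionic theories in 2D: the massive Thirring model, Nucl. Phys. B290 (1987), 363.

\bibitem{Dim} J. Dimock, Correlation functions for the Gross-Neveu model, Rev. Math. Phys. 37 (2025), 2450060.

\bibitem{DY} J. Dimock, C. Yuan, Structural stability of the RG flow in the Gross-Neveu model, Ann. Henri Poincar\'e 25 (2024), 5113.

\bibitem{DR} M. Disertori, V. Rivasseau, Continuous constructive fermionic renormalization, Ann. Henri Poincar\'e 1 (2000), 1.

\bibitem{Duch} P. Duch, Construction of Gross-Neveu model using Polchinski flow equation, arXiv:2403.18562.

\bibitem{FG} S. Fabbri, L. Goller, Chiral long-range order in three Euclidean lattice Gross-Neveu models, arXiv:2606.13075.

\bibitem{FMRS} J. Feldman, J. Magnen, V. Rivasseau, R. S\'en\'eor, A renormalizable field theory: the massive Gross-Neveu model in two dimensions, Commun. Math. Phys. 103 (1986), 67.

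\bibitem{FNW} P. Forg\'acs, F. Niedermayer, P. Weisz, The exact mass gap of the Gross-Neveu model I, II, Nucl. Phys. B367 (1991), 123 and 144.

\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. Lieb, B. Simon, Phase transitions and reflection positivity I, Commun. Math. Phys. 62 (1978), 1.

\bibitem{GK} K. Gawedzki, A. Kupiainen, Gross-Neveu model through convergent perturbation expansions, Commun. Math. Phys. 102 (1985), 1.

\bibitem{GN} D. Gross, A. Neveu, Dynamical symmetry breaking in asymptotically free field theories, Phys. Rev. D10 (1974), 3235.

\bibitem{KZ} V. Knizhnik, A. Zamolodchikov, Current algebra and Wess-Zumino model in two dimensions, Nucl. Phys. B247 (1984), 83.

\bibitem{Kohn} W. Kohn, Theory of the insulating state, Phys. Rev. 133 (1964), A171.

\bibitem{KMR} C. Kopper, J. Magnen, V. Rivasseau, Mass generation in the large N Gross-Neveu model, Commun. Math. Phys. 169 (1995), 121.

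\bibitem{LSM} E. Lieb, T. Schultz, D. Mattis, Two soluble models of an antiferromagnetic chain, Ann. Phys. 16 (1961), 407.

\bibitem{LJ} S. Lifson, J. Jackson, On the self-diffusion of ions in a polyelectrolyte solution, J. Chem. Phys. 36 (1962), 2410.

\bibitem{LNWW} M. L\"uscher, R. Narayanan, P. Weisz, U. Wolff, The Schr\"odinger functional: a renormalizable probe for non-abelian gauge theories, Nucl. Phys. B384 (1992), 168.

\bibitem{MS} O. McBryan, T. Spencer, On the decay of correlations in SO(n)-symmetric ferromagnets, Commun. Math. Phys. 53 (1977), 299.

\bibitem{OAI} OpenAI, The canonical massive continuum limit of the two-dimensional O(3) model; Sharp mass bounds for the two-dimensional O(4) model, preprints (2026), github.com/openai/math.

\bibitem{Sion} M. Sion, On general minimax theorems, Pacific J. Math. 8 (1958), 171.

\bibitem{Var} S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, in Asymptotic problems in probability theory, Pitman Res. Notes Math. 283 (1993), 75.

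\bibitem{Wit} E. Witten, Non-abelian bosonization in two dimensions, Commun. Math. Phys. 92 (1984), 455.

\end{thebibliography}

\end{document}
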